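\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ca}{\mathcal}
\newcommand{\on}{\operatorname}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\tr}{\on{tr}}
\newcommand{\U}{\on{U}}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\II}{\mathrm{II}_1}
\newcommand{\f}{\frac}
\newcommand{\p}{\partial}

\begin{document}

\title{Horn's problem in finite factors via Gelfand-Zeitlin}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a $\II$ factor. Bercovici, Collins, Dykema, Li and Timotin
proved that the eigenvalue functions of self-adjoint elements of $M$
with sum zero satisfy the Horn inequalities. The converse was known for
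factors such as ultrapowers, where approximate solutions yield exact ones.

We prove the converse for \emph{every} $\II$ factor, including the
hyperfinite factor, together with its multiplicative version. The main
step is a normal form: each solvable Horn problem has a solution built
from matrices with a common Gelfand-Zeitlin corner, and this solution is
nearly block diagonal, uniformly in the dimension. We also construct a
twist of Ginzburg-Weinstein type in any unital $C^*$-algebra. It gives
Thompson's conjecture in that generality, and a short proof that the
inequalities are necessary.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}\label{sec:intro}

By the work of Klyachko \cite{kl:st} and Knutson-Tao \cite{kn:ho}, the
possible eigenvalues of Hermitian matrices with sum zero are described by
the linear inequalities conjectured by Horn. The same question can be
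asked for self-adjoint elements of a $\II$ factor $M$. Bercovici-Li
\cite{be:em} answered it for the ultrapower $\ca{R}^\omega$ of the
hyperfinite factor $\ca{R}$, and Bercovici-Collins-Dykema-Li-Timotin
\cite{be:in} showed that the Horn inequalities are necessary in every $M$.
These results do not decide whether the inequalities are sufficient in a
given $M$, for instance in $\ca{R}$ or in a free group factor. Matrices
only provide approximate solutions, and the unit ball of $M$ is not
compact in the trace norm. In this paper we prove sufficiency for all $M$
(Theorem \ref{th:main}). Our tools come from the two constructions linked
by Alekseev-Meinrenken in \cite{al:gz}, Gelfand-Zeitlin systems and
Ginzburg-Weinstein twists. The heart of the proof is a pair of statements
about matrices, with which we begin.

Fix $m\ge 3$. A tuple $(\lambda_1,\ldots,\lambda_m)$ of non-increasing
vectors in $\R^n$ is \emph{solvable} if there are Hermitian $n\times n$
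matrices $A_j$, with eigenvalues $\lambda_j$, such that
\[ A_1+\cdots+A_m=0.\]
We call $(A_1,\ldots,A_m)$ a \emph{solution}. It is a
\emph{Gelfand-Zeitlin solution} if there is a Hermitian matrix $N$, with a
cyclic unit vector $v$, such that for all $j$
\begin{equation}\label{eq:gz}
[A_j,N_j]=0,\qquad N_j=N+j\,vv^*.
\end{equation}
In an orthonormal basis ending with $v$ we have
\[ N_j=\left(\begin{array}{cc}N^{(n-1)}&b\\ b^*&c+j\end{array}\right).\]
These are the bordered matrices from which the Gelfand-Zeitlin system is
built, cf. \cite[Section 2]{al:gz}. All $N_j$ have the same
Gelfand-Zeitlin variables below the top row. Their spectra are simple, so
that $A_j$ is a function of $N_j$.

\begin{theorem}\label{th:normal}
Every solvable tuple has a solution which is an orthogonal direct sum of
Gelfand-Zeitlin solutions.
\end{theorem}

For generic eigenvalues no solution is a proper direct sum. Nevertheless,
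the solutions from Theorem \ref{th:normal} almost split into small blocks.

\begin{theorem}\label{th:block}
Every solvable tuple with entries in $[-1,1]$ has a solution by real
symmetric matrices $A_j$ with the following property. For each integer
$K\ge 2$ there is an equivalence relation $\sim$ on $\{1,\ldots,n\}$, with
classes of at most $K$ elements, such that
\begin{equation}\label{eq:block}
\f{1}{n}\sum_{j=1}^m\ \sum_{x\not\sim y}|(A_j)_{xy}|^2\le\f{24\,m}{\sqrt{K}}.
\end{equation}
\end{theorem}

The point is that the eigenvalues and the sum are exact, while the bound
depends neither on $n$ nor on the eigenvalues.
\vskip.1in

Now let $M$ be a $\II$ factor with tracial state $\tau$. The
\emph{eigenvalue function} of a self-adjoint $a\in M$ is the bounded
non-increasing function $\lambda$ on $(0,1)$, unique up to null sets, with
$\tau(f(a))=\int_0^1 f(\lambda(x))\,dx$ for all continuous $f$. For any
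bounded non-increasing $\lambda$, let $\lambda^{[n]}\in\R^n$ be the vector
of averages
\[ \lambda^{[n]}_i=n\int_{(i-1)/n}^{i/n}\lambda(x)\,dx.\]
We say that $\lambda_1,\ldots,\lambda_m$ \emph{satisfy the Horn
inequalities} if $(\lambda_1^{[n]},\ldots,\lambda_m^{[n]})$ is solvable
for all $n$. By \cite{kl:st,kn:ho} this is an explicit system of linear
conditions, namely the trace identity and Horn's inequalities for each
$n$. See \cite{fu:ei} for a survey.

\begin{theorem}\label{th:main}
Let $M$ be any $\II$ factor, and let $\lambda_1,\ldots,\lambda_m$ be
bounded non-increasing functions on $(0,1)$. The following are equivalent:
\begin{enumerate}
\item[(a)] $\lambda_1,\ldots,\lambda_m$ satisfy the Horn inequalities.
\item[(b)] There are self-adjoint $a_j\in M$ with $a_1+\cdots+a_m=0$,
such that $a_j$ has eigenvalue function $\lambda_j$.
\item[(c)] There are invertible $g_j\in M$ with $g_1\cdots g_m=1$, such
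that $\log(g_jg_j^*)$ has eigenvalue function $\lambda_j$.
\end{enumerate}
\end{theorem}

The implications (b)$\Rightarrow$(a) and (c)$\Rightarrow$(a) are due to
\cite{be:in} and \cite{be:si}, and we give a different proof. To our
knowledge their converses are new. For the related Schur-Horn and Thompson
problems on diagonals, exact solutions in $\II$ factors were obtained by
Ravichandran \cite{ra:sh} and Kennedy-Skoufranis \cite{ke:th}. Theorem
\ref{th:unbounded} below extends the additive statement to unbounded
operators, hence to arbitrary probability measures.
\vskip.1in

\emph{Example.} Consider the equation $p_1+\cdots+p_m=\alpha\,1$ for
projections $p_j$. For irrational $\alpha$ it has no matrix solutions.
Ozawa \cite[Appendix]{mu:no} constructed solutions in $\ca{R}$, for
$m\ge5$ and an interval of values of $\alpha$. Theorem \ref{th:main}
shows that this is a general phenomenon. Whenever the equation can be
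solved in some $\II$ factor, it can be solved in $\ca{R}$, with the same
traces $\tau(p_j)$.
\vskip.1in

\emph{Remarks.} (i) One cannot prescribe one of the operators itself. If
$a,b$ are self-adjoint unitaries, then $d=a-b$ anticommutes with $c=a+b$,
and $d^2=4-c^2$. Suppose $c$ has the arcsine distribution, as happens for
free $a,b$ of trace zero. Then the unitary $\on{sign}(d)$ conjugates $c$
to $-c$. Hence an element with this distribution which generates a
singular maximal abelian subalgebra is not a sum of two self-adjoint
unitaries.

(ii) It matters that there is a single equation. The distribution of a sum
of two projections $p+q$ determines $\tau(pq)$. Systems of linear
equations with prescribed eigenvalue functions therefore encode
synchronous quantum correlations, and by \cite{ji:mi} their solvability
does depend on the factor.
\vskip.1in

We turn to the link with Poisson geometry. For matrices, the equivalence
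of (b) and (c) is Thompson's conjecture, proved by Klyachko \cite{kl:ra}.
Alekseev-Meinrenken-Woodward \cite{al:li}, building on \cite{al:po},
derived it from the Moser argument behind the Ginzburg-Weinstein
isomorphism $\mathfrak{u}(n)^*\cong \U(n)^*$ of \cite{gi:lp}. As in
\cite{al:gz}, the resulting maps have the form $\exp\circ\Ad_\psi$ for a
unitary \emph{twist} $\psi$. We find a twist given by a formula in which
the dimension does not appear. For a unital $C^*$-algebra $\A$, let
$\A_\sa$, $\A_+$ and $\U(\A)$ denote its self-adjoint, positive
invertible, and unitary elements. Write $x\cong y$ if $x,y$ are conjugate
under $\U(\A)$.

\begin{theorem}\label{th:twist}
For every unital $C^*$-algebra $\A$ there is a real-analytic map
$\psi\colon \A_\sa\times\A_\sa\to\U(\A)$, compatible with unital
$*$-homomorphisms, such that
\[ \gamma\colon \A_\sa\times\A_\sa\to\A_+\times\A_+,\qquad
\gamma(a,b)=\big(\exp(\Ad_{\psi(a,b)}a),\ \exp b\big)\]
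is a diffeomorphism, and such that $(X,Y)=\gamma(a,b)$ satisfies
\[ X^{-1/2}\,Y\,X^{-1/2}\cong \exp(b-a).\]
\end{theorem}

Thompson's conjecture for $C^*$-algebras follows (Corollary
\ref{cor:thompson}). Our verification is algebraic. No Poisson property of
$\gamma$ is used or claimed.

\section{Gelfand-Zeitlin solutions}\label{sec:gz}

In this Section we prove Theorem \ref{th:normal}. We isolate a special
solution by maximizing a linear functional. This idea is borrowed from the
`largest lifts' of Knutson-Tao \cite{kn:ho}, but we apply it to matrices
rather than honeycombs. The first Lemma is a classical fact on rank one
perturbations.

\begin{lemma}\label{lem:rankone}
Let $N$ be a Hermitian matrix with cyclic vector $v$, and put
$N_t=N+t\,vv^*$ for $t\in\R$. Then each $N_t$ has simple spectrum, and
$N_s,N_t$ have no common eigenvalue for $s\ne t$.
\end{lemma}
\begin{proof}
An eigenvector of $N_t$ orthogonal to $v$ would be an eigenvector of $N$,
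hence orthogonal to all $N^kv$. So there is no such eigenvector, and the
eigenspaces are one-dimensional. If $w,w'$ were eigenvectors of $N_s,N_t$
with the same eigenvalue, we would have
\[ 0=w^*(N_s-N_t)w'=(s-t)(w^*v)(v^*w'),\]
which is impossible for $s\ne t$.
\end{proof}

\begin{lemma}\label{lem:invariant}
Suppose $A_1,\ldots,A_m$ are Hermitian matrices with sum zero, and that
\eqref{eq:gz} holds for a Hermitian matrix $N$ and a vector $v$, not
necessarily cyclic. Then $V=\on{span}\{N^kv\,|\ k\ge0\}$ is invariant
under all $A_j$.
\end{lemma}
\begin{proof}
Both $V$ and $V^\perp$ are invariant under each $N_j$, and $N_j=N$ on
$V^\perp$. Let $u\in V^\perp$ be an eigenvector of $N$ with eigenvalue
$\kappa$, and let $w_j$ be the orthogonal projection of $A_ju$ to $V$.
Since $A_j$ commutes with $N_j$, we have $N_jw_j=\kappa w_j$. By Lemma
\ref{lem:rankone}, applied on $V$, at most one $w_j$ is non-zero. But
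$\sum_j w_j=0$, so all $w_j$ vanish. Such vectors $u$ span $V^\perp$.
Hence $V^\perp$, and therefore $V$, is invariant under the $A_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:normal}]
We use induction on $n$, the case $n=1$ being clear. If some solution has
a proper non-zero invariant subspace, it is an orthogonal direct sum of
two smaller solutions, and we apply the induction hypothesis to the
eigenvalues of each summand. We may thus assume that all solutions are
irreducible.

Let $\ca{O}_j$ be the manifold of Hermitian matrices with eigenvalues
$\lambda_j$. The solutions form the zero set $Z$ of the map
\[ \sigma\colon \ca{O}_1\times\cdots\times\ca{O}_m\to
\{H=H^*\,|\ \tr H=0\},\qquad \sigma=\sum_j A_j.\]
The image of $d\sigma$ consists of all $\sum_j[\xi_j,A_j]$ with $\xi_j$
skew-Hermitian. A Hermitian matrix orthogonal to this image commutes with
all $A_j$. At a point of $Z$ it is therefore a scalar. Thus $0$ is a
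regular value of $\sigma$.

Fix a unit vector $v$, and choose a point of the non-empty compact set $Z$
where the function
\[ \sum_{j=1}^m j\ v^*A_jv\]
is maximal. By the Lagrange multiplier rule there is a Hermitian matrix
$N$ such that, at this point,
\[ \sum_j\tr\big((N+j\,vv^*)\,[\xi_j,A_j]\big)=0\]
for all skew-Hermitian $\xi_j$. This is \eqref{eq:gz}. By Lemma
\ref{lem:invariant} and irreducibility, $v$ is cyclic for $N$.
\end{proof}

\section{Matrices of small displacement rank}\label{sec:rank}

If $B$ commutes with $N+t\,vv^*$, then $[N,B]=-t[vv^*,B]$ has rank at most
two. We will show that this alone forces $B$ to be nearly block diagonal.
Throughout this Section, $N$ is a real diagonal $n\times n$ matrix with
distinct diagonal entries. We label rows and columns by the set
$\Lambda\subset\R$ of these entries. A \emph{contraction} is a matrix of
operator norm at most $1$.

\subsection{Separated intervals}
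The following estimate is a simple case of the decay of singular values
for matrices with displacement structure, see Beckermann-Townsend
\cite{be:to}.

\begin{lemma}\label{lem:sep}
Let $B$ be a contraction with $\on{rank}[N,B]\le2$. Then for all $c\in\R$
and $\rho>0$,
\[ \sum_{|x-c|\le\rho,\ \ |y-c|\ge2\rho}|B_{xy}|^2\le\f{8}{3}.\]
\end{lemma}
\begin{proof}
Let $C$ be the submatrix of $B$ with the indicated rows and columns. Let
$D$ and $D'$ be the diagonal matrices with entries $x-c$ and $y-c$, for
these rows and columns respectively. Then $DC-CD'$ is a submatrix of
$[N,B]$. Hence $C-DC(D')^{-1}$ has rank at most $2$, and by telescoping,
$C-D^kC(D')^{-k}$ has rank at most $2k$. Since $\|D^kC(D')^{-k}\|\le
2^{-k}$, the singular values of $C$ with indices $2k+1$ and $2k+2$ are at
most $2^{-k}$. The sum of their squares over $k\ge0$ is at most
$2\sum_k4^{-k}=8/3$.
\end{proof}

\subsection{Construction of the blocks}
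The set $\Lambda$ may be very unevenly spaced. To deal with this, we use
random dyadic grids as in Nazarov-Treil-Volberg \cite{na:tb}.

\begin{proposition}\label{prop:block}
Let $B_1,\ldots,B_m$ be contractions with $\on{rank}[N,B_j]\le2$. For each
integer $K\ge2$ there is an equivalence relation on $\Lambda$, with
classes of at most $K$ elements, for which $B_1,\ldots,B_m$ satisfy
\eqref{eq:block}.
\end{proposition}
\begin{proof}
Give the ordered pair $(x,y)$ the weight $\sum_j|(B_j)_{xy}|^2$. The total
weight is at most $mn$. Define an integer $r\ge0$ by $2^r\le
\sqrt{K}<2^{r+1}$, and fix $L>2^{r+1}\on{diam}(\Lambda)$. Given
$\theta\in[0,L]$, the \emph{dyadic intervals} are the sets
\[ \theta+\ell\,[i,i+1),\qquad i\in\Z,\quad \ell=L,\ L/2,\ L/4,\ldots.\]

\emph{Step 1: Choice of the grid.} Call a pair $x\ne y$ \emph{bad} if some
dyadic interval of length greater than $2^r|x-y|$ contains exactly one of
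$x,y$. Let $\ell$ be the smallest dyadic length greater than $2^r|x-y|$.
Since the grids are nested, a bad pair is separated by a point of
$\theta+\ell\Z$. For uniformly distributed $\theta$, this has probability
$|x-y|/\ell<2^{-r}$. We can thus fix $\theta$ so that the bad pairs have
total weight at most $2^{-r}mn$.

\emph{Step 2: Choice of the classes.} Initially all points of $\Lambda$
are unused. As long as some dyadic interval contains more than $K/2$
unused points, select a shortest one. (It exists, since such an interval
contains at least two points.) Each of its halves contains at most $K/2$
unused points. Declare the unused points of the selected interval to be a
class, and mark them as used. The process stops after at most $2n/K$
steps. Since at most two dyadic intervals of length $L$ meet $\Lambda$, at
most $K$ points remain. They form the last class.

\emph{Step 3: The estimate.} Suppose $x\not\sim y$, and that the class of
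$x$ was formed first, from the interval $I$. Then $x\in I$, and $y\notin
I$ because $y$ was still unused. If the pair is not bad, then $|x-y|\ge
2^{-r}|I|$. Divide $I$ into $2^{r+1}$ equal parts, of radius
$\rho=2^{-r-2}|I|$, and let $c$ be the center of the part containing $x$.
Then $|x-c|\le\rho$ and $|y-c|\ge3\rho$. Apply Lemma \ref{lem:sep} to
$B_j$ and to $B_j^*$. It shows that the pairs $(x,y)$ and $(y,x)$ arising
in this way from a given $I$ have total weight at most $2\cdot
2^{r+1}\cdot\f{8}{3}m$. The weight of all inequivalent pairs is therefore
at most
\[ 2^{-r}mn+\f{2n}{K}\cdot 2^{r+2}\cdot\f{8m}{3}
\le\Big(2+\f{64}{3}\Big)\f{mn}{\sqrt K}\le\f{24\,mn}{\sqrt K}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:block}]
By Theorem \ref{th:normal} it suffices to treat a Gelfand-Zeitlin
solution, since \eqref{eq:block} is preserved under direct sums. Choose an
orthonormal eigenbasis of $N$ in which $v$ has real coordinates. By Lemma
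\ref{lem:rankone}, $N$ has distinct diagonal entries, and $A_j$ is a real
polynomial in the real symmetric matrix $N_j$. Now apply Proposition
\ref{prop:block} with $B_j=A_j$.
\end{proof}

\section{Ginzburg-Weinstein twists in $C^*$-algebras}\label{sec:twist}

Let $\A$ be a unital $C^*$-algebra. We obtain the twist $\psi$ as the time
one value of a flow, following the pattern of Moser's method in
\cite{al:gz}.

\subsection{An identity for triangles}
Given $X_1,X_2,X_3\in\A_+$, put
\[ L_{ij}=\log(X_i^{-1}X_j)=-L_{ji}.\]
The logarithm is defined since $X_i^{-1}X_j$ is similar to an element of
$\A_+$. On the simplex $\Delta=\{t\in\R^3_{\ge0}\,|\ t_1+t_2+t_3=1\}$
consider the functions
\[ S=t_1X_1+t_2X_2+t_3X_3,\qquad
F=\big[S^{-1}(X_2-X_1),\ S^{-1}(X_3-X_1)\big],\]
and define
\begin{equation}\label{eq:U}
U_j=\int_\Delta t_j\,F\,S^{-1}X_j\ dt_2\,dt_3,\qquad j=1,2,3.
\end{equation}
Part (c) of the next Lemma plays the role of the first Kashiwara-Vergne
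equation, whose relation with Moser flows is explained in \cite{al:ka}.

\begin{lemma}\label{lem:triangle}
The following identities hold:
\begin{enumerate}
\item[(a)] $U_j^*X_j+X_jU_j=0$.
\item[(b)] $L_{ij}^*X_j=X_jL_{ij}$.
\item[(c)] $L_{12}+L_{23}+L_{31}+U_1+U_2+U_3=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The element $FS^{-1}$ is skew-adjoint, hence so is $X_jFS^{-1}X_j$. This
gives (a). For $W=X_i^{-1}X_j$ we have $W^*=X_jWX_j^{-1}$, which gives
(b). For (c), consider the $\A$-valued 1-form $\alpha=S^{-1}dS$ on
$\Delta$. It satisfies
\[ d\alpha=-\alpha\wedge\alpha=-F\,dt_2\wedge dt_3,\]
and its integral along the edge from the $i$th to the $j$th vertex is
\[ \int_0^1(1+t(W-1))^{-1}(W-1)\,dt=L_{ij}.\]
By Stokes' theorem, $L_{12}+L_{23}+L_{31}=-\int_\Delta F\,dt_2\,dt_3$.
The right hand side equals $-(U_1+U_2+U_3)$, because $\sum_j
t_jS^{-1}X_j=1$.
\end{proof}

\subsection{The flow}
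For $a,b\in\A_\sa$ and $s\in\R$ let
\[ V_s(a,b)=\f{1}{2s}\,U_1(1,e^{sa},e^{sb}).\]
By Lemma \ref{lem:triangle}(a) this element is skew-adjoint. Since $F$ is
divisible by $s^2$, the function $V$ is real-analytic in $(s,a,b)$,
including at $s=0$. The bound $S\ge e^{-|s|(\|a\|+\|b\|)}$ shows that $V$
and its first derivatives are bounded on bounded sets. Consider the
differential equations
\begin{equation}\label{eq:flow}
\dot{a}_s=[a_s,V_s(a_s,b)],\qquad \dot\psi_s=-V_s(a_s,b)\,\psi_s,\qquad
a_0=a,\quad\psi_0=1.
\end{equation}
The element $\psi_s$ is unitary, and $a_s=\Ad_{\psi_s}a$. In particular
the first equation preserves the norm, so its solutions exist for all
times, in both directions.

\begin{proof}[Proof of Theorem \ref{th:twist}]
Put $\psi(a,b)=\psi_1$. This map is real-analytic and compatible with
unital $*$-homomorphisms. The time one map $(a,b)\mapsto(a_1,b)$ is a
diffeomorphism of $\A_\sa\times\A_\sa$, and so $\gamma$ is a
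diffeomorphism.

Consider the curve of triples $X_1=1$, $X_2=e^{sa_s}$, $X_3=e^{sb}$. By
\eqref{eq:flow},
\begin{align*}
2s\dot X_2&=(L_{12}+U_1)^*X_2+X_2(L_{12}+U_1),\\
2s\dot X_3&=L_{13}^*X_3+X_3L_{13}.
\end{align*}
Let $Q=L_{12}+U_1+U_2$. By Lemma \ref{lem:triangle}(c) we have
$L_{13}=Q+L_{23}+U_3$. Using parts (a) and (b), the equations become
\[ 2s\dot X_2=Q^*X_2+X_2Q,\qquad
2s\dot X_3=Q^*X_3+X_3Q+2X_3L_{23}.\]
For $W=X_2^{-1}X_3$ it follows that
\[ 2s\dot W=[W,Q]+2W\log W.\]
Hence $c_s=s^{-1}\log W$ satisfies $\dot c_s=[c_s,Q/2s]$. Both $c_s$ and
$Q/2s$ extend continuously to $s=0$, with $c_0=b-a$. Thus
$c_s=G_s^{-1}(b-a)G_s$, where $\dot G_s=G_s\,Q/2s$ and $G_0=1$.

Taking $s=1$, we conclude that $X_2^{-1/2}X_3X_2^{-1/2}$ is similar to
$e^{b-a}$. Similar self-adjoint elements are unitarily conjugate. Indeed,
if $c'g=gc$ with $c,c'$ self-adjoint and $g$ invertible, then $g^*g$
commutes with $c$, and the unitary $g(g^*g)^{-1/2}$ conjugates $c$ to
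$c'$.
\end{proof}

\subsection{Products of double cosets}
For $c\in\A_\sa$, let $\ca{O}(c)$ be its unitary conjugacy class, and let
\[ \ca{D}(c)=\U(\A)\,e^{c/2}\,\U(\A)
=\{g\text{ invertible}\,|\ gg^*\cong e^c\}.\]

\begin{corollary}[Thompson's conjecture for $C^*$-algebras]
\label{cor:thompson}
For all $k\ge1$ and $c_1,\ldots,c_k\in\A_\sa$,
\[ \ca{D}(c_1)\cdots\ca{D}(c_k)=
\bigcup_{c\,\in\,\ca{O}(c_1)+\cdots+\ca{O}(c_k)}\ca{D}(c).\]
In particular, $1\in\ca{D}(c_1)\cdots\ca{D}(c_k)$ if and only if
$0\in\ca{O}(c_1)+\cdots+\ca{O}(c_k)$.
\end{corollary}
\begin{proof}
By induction it is enough to consider $k=2$. Suppose $a\cong c_1$ and
$c-a\cong c_2$, and let $(X,Y)=\gamma(a,c)$. Then
\[ e^{c/2}=X^{1/2}\cdot X^{-1/2}Y^{1/2}\in\ca{D}(c_1)\ca{D}(c_2),\]
and the product is invariant under left and right multiplication by
unitaries. Conversely, given $g_j\in\ca{D}(c_j)$, put $X=g_1g_1^*$ and
$Y=g_1g_2g_2^*g_1^*$. Since $X^{-1/2}g_1$ is unitary,
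$X^{-1/2}YX^{-1/2}\cong e^{c_2}$. Write $(X,Y)=\gamma(a,c)$. Then $a\cong
c_1$, $c-a\cong c_2$, and $g_1g_2\in\ca{D}(c)$.
\end{proof}

Taking $\A=M$, we obtain the equivalence of (b) and (c) in Theorem
\ref{th:main}.

\section{Horn's problem in finite factors}\label{sec:horn}

\subsection{Necessity}\label{subsec:nec}
Let $e_1,e_2,e_3$ be the standard basis of $\R^3$. A \emph{hive} of size
$n$ is a real function $h$ on the integer points of $n\Delta$ such that
\begin{equation}\label{eq:hive}
h(p+\epsilon(e_i-e_k))+h(p+\epsilon(e_j-e_k))\ \ge\
h(p)+h(p+\epsilon(e_i+e_j-2e_k))
\end{equation}
holds with $\epsilon=1$, whenever $\{i,j,k\}=\{1,2,3\}$ and all four
points lie in $n\Delta$. Its \emph{boundary} consists of the three vectors
of successive increments along the edges from $ne_j$ to $ne_{j+1}$, with
indices modulo $3$. We use the theorem of Knutson-Tao, in the form stated
in \cite{sp:ho} (see also \cite{kn:ho,kn:pu,mo:ho}): \emph{a triple of
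vectors is solvable if and only if it is the boundary of a hive.}

Speyer \cite{sp:ho} showed that the determinant of a pencil of three
positive matrices determines an approximate hive. We replace the
determinant by its Fuglede-Kadison version \cite{fu:ka}, and use the twist
to remove the error. The passage from submodularity to \eqref{eq:hive} is
the standard conjugacy of discrete convex analysis \cite{mu:di}.

\begin{proposition}\label{prop:nec}
Let $a_1,\ldots,a_m\in M$ be self-adjoint with sum zero. Then their
eigenvalue functions $\lambda_j$ satisfy the Horn inequalities.
\end{proposition}
\begin{proof}
Suppose first that $m=3$. For $s>0$ put $X_1=1$ and
$(X_2,X_3)=\gamma(sa_1,-sa_3)$. By Theorem \ref{th:twist},
\begin{equation}\label{eq:sides}
X_j^{-1/2}X_{j+1}X_j^{-1/2}\cong e^{sa_j},\qquad j=1,2,3.
\end{equation}
For $\xi\in\R^3$ and $p\in\Delta$ define
\[ S(\xi)=\sum_je^{\xi_j}X_j,\qquad \Phi(\xi)=\tau(\log S(\xi)),\qquad
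h(p)=\inf_\xi\big(\Phi(\xi)-p\cdot\xi\big).\]
The infimum is finite, since $\Phi(\xi)\ge\xi_j+\tau(\log X_j)$ for each
$j$. The expression $\Phi(\xi)-p\cdot\xi$ does not change if the same
constant is added to all $\xi_j$. For $i\neq j$ we have
\[ \f{\p^2\Phi}{\p\xi_i\,\p\xi_j}
=-e^{\xi_i+\xi_j}\,\tau(S^{-1}X_iS^{-1}X_j)\le0.\]
Hence $\Phi(\xi)+\Phi(\xi')\ge\Phi(\xi\wedge\xi')+\Phi(\xi\vee\xi')$,
where $\wedge$ and $\vee$ are the coordinatewise minimum and maximum.

We claim that $h$ satisfies \eqref{eq:hive} for all $\epsilon>0$. Write
the inequality as $h(q)+h(q')\ge h(p)+h(p')$, and take any $\xi,\xi'$ with
$\xi_k=\xi'_k=0$. Then
\[ q\cdot\xi+q'\cdot\xi'=p\cdot(\xi+\xi')+\epsilon(\xi_i+\xi'_j)
\le p\cdot(\xi\wedge\xi')+p'\cdot(\xi\vee\xi').\]
It follows that $(\Phi(\xi)-q\cdot\xi)+(\Phi(\xi')-q'\cdot\xi')\ge
h(p)+h(p')$. Taking the infimum proves the claim.

Next let $p=(1-x)e_j+xe_{j+1}$ be a point on an edge. Since $\Phi$ is
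increasing in the remaining variable $\xi_{j+2}$, we may let that variable
tend to $-\infty$. By \cite{fu:ka}, $\tau(\log(g^*Xg))=\tau(\log
X)+\tau(\log g^*g)$ for $g$ invertible and $X$ positive invertible.
Together with \eqref{eq:sides} this gives
\[ h(p)=\tau(\log X_j)+\inf_{r\in\R}\Big(\int_0^1
\log\big(1+e^{r+s\lambda_j(y)}\big)\,dy-xr\Big).\]
The function $\log(1+e^z)$ exceeds $\max(z,0)$ by at most $\log2$. With
$\max(z,0)$ in its place, the infimum equals $s\int_0^x\lambda_j$.
Therefore
\[ 0\le h(p)-\tau(\log X_j)-s\int_0^x\lambda_j(y)\,dy\le\log 2.\]
Thus $p\mapsto\f{n}{s}h(p/n)$ is a hive of size $n$, whose boundary is
entrywise within $\f{n}{s}\log2$ of
$(\lambda_1^{[n]},\lambda_2^{[n]},\lambda_3^{[n]})$. The set of solvable
triples is closed, so the case $m=3$ follows by letting $s\to\infty$.

For general $m$, put $b_j=a_1+\cdots+a_j$, and apply the case $m=3$ to the
triples $(b_{j-1},a_j,-b_j)$ for $2\le j\le m-1$. We obtain $n\times n$
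solutions in which the two matrices representing each $b_j$ have the same
eigenvalues. After successive unitary conjugations these two matrices
agree, and the solutions combine to a solution for
$(\lambda_1^{[n]},\ldots,\lambda_m^{[n]})$.
\end{proof}

\subsection{Sufficiency}\label{subsec:suf}
Recall that a von Neumann algebra $\ca{N}\subset B(H)$ is \emph{injective}
if there is a unital completely positive (u.c.p.) projection
$B(H)\to\ca{N}$. Equivalently, u.c.p. maps into $\ca{N}$ extend to any
larger unital $C^*$-algebra. Algebras of type I are injective. We need
Connes' theorem \cite{co:cl}, \cite[Chapter XVI]{ta:th}: \emph{an
injective von Neumann algebra with separable predual is generated by an
increasing sequence of finite-dimensional $*$-subalgebras.}

Given a sequence of sizes $n_k$ and a free ultrafilter $\omega$, let
$(\ca{M},\tau)$ be the tracial ultraproduct of the algebras $M_{n_k}(\C)$,
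and write $\|x\|_2=\tau(x^*x)^{1/2}$.

\begin{proposition}\label{prop:embed}
For each $k$ let $B^{(k)}_1,\ldots,B^{(k)}_m$ be contractions of size
$n_k$. Suppose that for all $k$ and all $K\ge2$ they satisfy
\eqref{eq:block}, for some equivalence relation with classes of at most
$K$ elements. Let $\ca{N}\subset\ca{M}$ be the von Neumann algebra
generated by the classes $b_j$ of the sequences $(B_j^{(k)})_k$. Then
$\ca{N}$ has a unital trace-preserving embedding into every $\II$ factor
$M$.
\end{proposition}
\begin{proof}
For fixed $K$, let $\ca{B}_K\subset\ca{M}$ be the ultraproduct of the
corresponding algebras of block diagonal matrices. It is a quotient of an
algebra of the form $\bigoplus_{d\le K}\ell^\infty(I_d)\otimes M_d(\C)$.
Hence it is a von Neumann algebra of type I. Let
$E_K\colon\ca{M}\to\ca{B}_K$ and $E\colon\ca{M}\to\ca{N}$ be the
trace-preserving conditional expectations. By \eqref{eq:block},
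\[ \|b_j-E_Kb_j\|_2^2\le 24\,m/\sqrt K.\]
The set of $x\in\ca{M}$ with $\|x-E_Kx\|_2\to0$ is closed in $\ca{M}$ for
$\|\cdot\|_2$. It is also a unital $*$-algebra, because
\[ \|xy-(E_Kx)(E_Ky)\|_2\le\|x-E_Kx\|_2\,\|y\|+\|x\|\,\|y-E_Ky\|_2.\]
It therefore contains $\ca{N}$.

Represent $\ca{M}$ faithfully and normally on a Hilbert space $H$. Since
$\ca{B}_K$ is injective, $E_K$ extends to a u.c.p. map $\tilde E_K\colon
B(H)\to\ca{B}_K$. The u.c.p. maps $E\circ\tilde E_K\colon B(H)\to\ca{N}$
have a cluster point in the topology of pointwise weak-$*$ convergence,
and this cluster point restricts to the identity on $\ca{N}$. So $\ca{N}$
is injective. Being finitely generated and tracial, it has separable
predual. By Connes' theorem it is generated by finite-dimensional unital
subalgebras $\ca{N}_1\subset\ca{N}_2\subset\cdots$.

Each $\ca{N}_i$ has a unital trace-preserving embedding into $M$, and any
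two such embeddings are unitarily conjugate. We can thus choose them to be
compatible with the inclusions. Their union preserves the trace, and hence
extends to $\ca{N}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Corollary \ref{cor:thompson} gives (b)$\Leftrightarrow$(c), and
Proposition \ref{prop:nec} gives (b)$\Rightarrow$(a). Assume (a). After
rescaling, $|\lambda_j|\le1$. For each $n$, let
$A_1^{(n)},\ldots,A^{(n)}_m$ be the solution for
$(\lambda_1^{[n]},\ldots,\lambda_m^{[n]})$ provided by Theorem
\ref{th:block}. The classes $a_j\in\ca{M}$ of these sequences are
self-adjoint with sum zero. The step functions defined by
$\lambda_j^{[n]}$ converge boundedly and almost everywhere to $\lambda_j$,
so $a_j$ has eigenvalue function $\lambda_j$. By Proposition
\ref{prop:embed}, the algebra generated by the $a_j$ embeds into $M$,
preserving the trace. The images of the $a_j$ satisfy (b).
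\end{proof}

\emph{Remark.} The proof produces a solution which generates a hyperfinite
algebra. In particular, if the eigenvalue functions determine the joint
distribution of $a_1,\ldots,a_m$ uniquely, then every solution generates a
hyperfinite algebra.

\subsection{Unbounded operators}
The closed densely defined operators affiliated with $M$ form a
$*$-algebra. For $x$ in this algebra, let $\on{rk}(x)$ denote the trace of
its support projection. This rank function is subadditive, and vanishes
only at $0$. Since Proposition \ref{prop:block} applies to all bounded
functions of the $A_j$ alike, our method extends to this setting.

\begin{theorem}\label{th:unbounded}
Let $M$ be any $\II$ factor, and let $\mu_1,\ldots,\mu_m$ be Borel
probability measures on $\R$. The following are equivalent:
\begin{enumerate}
\item[(a)] $(\mu_1,\ldots,\mu_m)$ is a weak limit of tuples of eigenvalue
distributions of Hermitian matrices with sum zero.
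\item[(b)] There are self-adjoint operators $a_j$ affiliated with $M$,
with distributions $\mu_j$ and sum zero.
\end{enumerate}
\end{theorem}
\begin{proof}
Assume (b), and let $p_r=\bigwedge_j1_{[-r,r]}(a_j)$. Then $\tau(p_r)\to1$
as $r\to\infty$. The operators $p_ra_jp_r$ are bounded with sum zero, so
their distributions satisfy (a) by Proposition \ref{prop:nec}. Since
$\on{rk}(a_j-p_ra_jp_r)\le2(1-\tau(p_r))$, these distributions converge
weakly to the $\mu_j$. This proves (a).

Assume (a), and let $(A^{(k)}_1,\ldots,A_m^{(k)})$ be an approximating
sequence. By Theorem \ref{th:normal} we may take its terms to be direct
sums of Gelfand-Zeitlin solutions. On each summand the resolvent
$B_j^{(k)}=(A_j^{(k)}-\sqrt{-1})^{-1}$ is a contraction commuting with
$N_j$. By Proposition \ref{prop:block}, applied in an eigenbasis of $N$,
the resolvents satisfy the hypothesis of Proposition \ref{prop:embed}. The
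class $b_j\in\ca{M}$ is normal, and its distribution is the image of
$\mu_j$ under $x\mapsto(x-\sqrt{-1})^{-1}$. Hence $b_j$ is the resolvent
of a self-adjoint operator $a_j$ affiliated with $\ca{N}$, with
distribution $\mu_j$. For $f\in C_c(\R)$, the element $f(a_j)$ is the
class of the sequence $f(A_j^{(k)})$.

Choose $f\in C_c(\R)$ with $f(x)=x$ for $|x|\le r$, and put
$\delta_r=\sum_j\mu_j(\{|x|\ge r\})$. The matrix $\sum_jf(A_j^{(k)})$
vanishes on the intersection of the spectral subspaces of the $A^{(k)}_j$
for $[-r,r]$. Passing to the limit, we find
$\on{rk}(\sum_jf(a_j))\le\delta_r$. Also
$\sum_j\on{rk}(a_j-f(a_j))\le\delta_r$. Thus
$\on{rk}(\sum_ja_j)\le2\delta_r$ for all $r$, and so $\sum_ja_j=0$.
Finally, the embedding $\ca{N}\to M$ from Proposition \ref{prop:embed}
extends to affiliated operators.
\end{proof}

\subsection{Products of unitaries}
There is a third classical version of Horn's problem, concerning unitary
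matrices with prescribed eigenvalues and product $1$, see \cite{fu:ei}.
The Lagrange multiplier argument of Section \ref{sec:gz} again produces a
Hermitian matrix whose commutators with the solution have bounded rank.
However, we know no analogue of Lemma \ref{lem:invariant} to control its
eigenvalue multiplicities. The flow of Section \ref{sec:twist} relies on
positivity, and does not apply either. We leave the unitary version of
Theorem \ref{th:main} open.

\end{document}
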